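\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\rarrow}{\longrightarrow}
\newcommand{\ot}{\otimes}
\newcommand{\lot}{\otimes^{\mathbb L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Loc}{Loc}
\newcommand{\modl}{{\operatorname{\mathsf{--mod}}}}
\newcommand{\ctra}{{\operatorname{\mathsf{-ctra}}}}
\newcommand{\qs}{{\mathsf{qs}}}
\newcommand{\sD}{\mathsf D}
\newcommand{\boZ}{\mathbb Z}
\newcommand{\boQ}{\mathbb Q}
\newcommand{\boL}{\mathbb L}
\newcommand{\boR}{\mathbb R}
\newcommand{\s}{\mathbf s}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fP}{\mathfrak P}
\newcommand{\Kinf}{K_\infty^\vee}

\newcommand{\Section}[1]{\bigskip\section{#1}\medskip}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
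\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\begin{document}

\title[Absolute integral closures and weak proregularity]
{Absolute integral closures, weak proregularity, \\
and idealistic completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 Let $R$ be a complete Noetherian normal local domain of dimension at
least two containing~$\boQ$.
 We show that its absolute integral closure $R^+$ is the direct sum of
all the indecomposable reflexive $R$-modules, each taken $|R|$ times.
 Consequently, a finitely generated ideal of $R^+$ is weakly proregular
exactly when its cohomological dimension is at most two.
 Answering a question of Bhatt, Iyengar, and Ma, we prove that any
Noetherian local domain containing $\boQ$ is regular as soon as one of
the modules $\Tor_i^R(R^+,k)$ vanishes.
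 We also settle three questions of Positselski on idealistic derived
completion and torsion.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
\medskip

\setcounter{subsection}{-1}
\subsection{{}}
 To a finitely generated ideal $I$ of a commutative ring,
Positselski~\cite{Pos} assigns three triangulated categories of derived
$I$-adically complete complexes.
 He shows that the functors comparing them are all equivalences precisely
when $I$ is weakly proregular.
 Does the distinction matter for any ring that one would study for other
reasons?
 And when weak proregularity fails, how much of the na\"\i ve theory of
completion survives?

 The answer to the first question is that it does.
 Take the absolute integral closure of $\mathbb C[[x_1,\dotsc,x_d]]$ and
the ideal generated by the variables.
 Counting up to the comparison functors, one finds one category for
$d\le2$, two for $d=3$, and three for $d\ge4$.
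 This follows from a complete description of the absolute integral
closure as a module, which is our main result.
 The answer to the second question is that sometimes nothing survives.

\subsection{{}}
 The \emph{absolute integral closure} $R^+$ of a domain $R$ is its integral
closure in an algebraic closure of the field of fractions.
 For an excellent local domain of characteristic~$p$, it is a big
Cohen--Macaulay algebra, by a theorem of Hochster and Huneke~\cite{HH}.
 Bhatt~\cite{Bh} proved a version of this in mixed characteristic.
 For rings containing $\boQ$ the statement is well known to fail from
dimension three on: the trace splits off every normal finite extension,
and such an extension need not be Cohen--Macaulay.

 We show that every module which could split off in this way does so.
 If $R$ is a complete Noetherian normal local domain containing $\boQ$ and
$\dim R\ge2$, then
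\begin{equation} \label{main-formula}
 R^+\,\simeq\,\bigoplus\nolimits_E E^{(|R|)},
\end{equation}
where $E$ ranges over the isomorphism classes of indecomposable finitely
generated reflexive $R$-modules, and $E^{(|R|)}$ is the direct sum of $|R|$
copies of~$E$.
 This is Corollary~\ref{complete-case}.
 Theorem~\ref{structure-thm} is a version for rings that are not complete.

\subsection{{}}
 Two applications are given.
 Theorem~\ref{wpr-thm} says that a finitely generated ideal $I\subset R^+$
is weakly proregular if and only if $H^i_I(R^+)=0$ for all $i\ge3$.
 It also determines which of the conditions into which weak proregularity
is divided in~\cite[Proposition~3.5]{Pos} are violated.

 The situation in characteristic~$p$ is the opposite one.
 There, systems of parameters of an excellent local domain $(R,\m,k)$ are
weakly proregular on~$R^+$.
 Bhatt, Iyengar, and Ma~\cite[Section~4]{BIM} used this to prove that $R$
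is regular whenever $\Tor_i^R(R^+,k)=0$ for a single $i\ge1$
(see~\cite{Hay} for a recent development of the method).
 They asked whether the same is true for Noetherian local domains
containing~$\boQ$.
 Patankar~\cite{Pat} treated the graded case in dimension two.
 Theorem~\ref{wpr-thm} shows that the method of~\cite{BIM} is unavailable
in dimension three and higher.
 Nevertheless, the answer is always positive, with no excellence
assumption (Theorem~\ref{regularity-thm}).

\subsection{{}}
 Here is how a reflexive module $E$ is found inside~$R^+$.
 A sufficiently general endomorphism $\theta$ of $E$ has a squarefree
discriminant.
 Hence the ring $S=R[\theta]$ is normal, and $E$ becomes a divisorial ideal
of~$S$.
 A divisorial ideal, in turn, is the odd part of a normal double cover.

 The first step is the spectral cover construction,
for which see~\cite{Schw,BNR}.
 The second one is the usual construction of cyclic covers.
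 Both require a local Bertini theorem in the spirit of Flenner~\cite{Fl},
and we prove the nonlinear version that we need in
Section~\ref{squarefree-secn}.
 The nearest precursors of~\eqref{main-formula} known to us are
the construction of normal domains with prescribed local cohomology by
Evans and Griffith~\cite{EG}, and the realization of vector bundles on
curves, up to a twist, as Tschirnhausen bundles by Deopurkar and
Patel~\cite{DP}.

\subsection{{}}
 We turn to the second question.
 In Yekutieli's terminology~\cite{Yek}, the \emph{idealistic} derived
completion and torsion functors $\boL\Lambda_I$ and $\boR\Gamma_I$ are
the derived functors of
$$
 \Lambda_I(M)=\varprojlim\nolimits_n M/I^nM
 \quad\text{and}\quad
 \Gamma_I(M)=\varinjlim\nolimits_n\Hom_R(R/I^n,M).
$$
 A complex $M$ is \emph{idealistically complete} if
$M\rarrow\boL\Lambda_I(M)$ is an isomorphism in the derived category, and
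\emph{idealistically torsion} if $\boR\Gamma_I(M)\rarrow M$ is one.
 Positselski asks whether a nonzero idealistically complete complex exists
for every $I\ne R$, whether a nonzero idealistically torsion one does, and
whether the two functors must have finite homological
dimension~\cite[Sections~5--6 and Remark~6.1]{Pos}.

 All three answers are negative, and the whole picture can be described
when the ring $R/I$ is Noetherian.
 Both classes of complexes are then governed by a subset of $\Spec R/I$,
which can be arbitrary (Theorem~\ref{classification-thm} and
Example~\ref{any-subset-ex}).
 The homological dimension is finite only if $I$ is weakly proregular
(Theorem~\ref{dimension-thm}).
 The proof of the latter fact combines the Hopf algebra structure on
$\Tor$, which goes back to Assmus~\cite{As}, with an amplitude inequality
of the kind proved by Iversen and J\o rgensen~\cite{Iv,Jor}.

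\subsection{{}} \label{notation}
 We collect the notation and the facts that will be used; see~\cite{Pos}
for details.
 All rings are commutative.
 For generators $\s=(s_1,\dotsc,s_m)$ of $I\subset R$, put
$\s^n=(s_1^n,\dotsc,s_m^n)$.
 Let $K(R;\s^n)$ be the Koszul complex, and write $H_j(\s^n;M)$ for
the homology of $K(R;\s^n)\ot_RM$.
 Set $\Kinf=\varinjlim_n\Hom_R(K(R;\s^n),R)$ and
$H^i_I(M)=H^i(\Kinf\ot_RM)$.

 A tower is \emph{pro-zero} if each of its terms receives a zero transition
map.
 The ideal $I$ is \emph{weakly proregular} if the towers $H_j(\s^n;R)$ are
pro-zero for all $j\ge1$.
 For a finitely generated module $M$ over a Noetherian ring, the towers
$H_j(\s^n;M)$ with $j\ge1$ are pro-zero~\cite[Lemma~2.5]{LC}.

 The \emph{sequential completion} of $M$ is $\boR\Hom_R(\Kinf,M)$.
 For a module $M$ one has exact sequences
\begin{multline} \label{milnor}
 0\rarrow\varprojlim\nolimits^1_n H_{j+1}(\s^n;M)\rarrow
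 H_j\,\boR\Hom_R(\Kinf,M) \\
 \rarrow\varprojlim\nolimits_n H_j(\s^n;M)\rarrow0.
\end{multline}
 For $j=0$, the middle term is denoted by $\Delta_I(M)$ and the right-hand
one is $\Lambda_I(M)$.

 A module $C$ is an \emph{$I$-contramodule} if $\Ext_R^*(R[s^{-1}],C)=0$ for
all $s\in I$.
 It is \emph{quotseparated} if, in addition, it is a quotient of
an $I$-adically separated and complete module.
 The three categories mentioned above, with their comparison functors, are
$$
 \sD(R\modl_{I\ctra}^\qs)\overset\beta\rarrow
 \sD(R\modl_{I\ctra})\overset\zeta\rarrow\sD_{I\ctra}(R\modl).
$$
 The last one consists of the complexes with contramodule homology, which
are called \emph{sequentially complete}.
 Complexes with $I$-torsion homology are called \emph{sequentially torsion}.
 The functor $\beta$ is an equivalence if and only if
$\Delta_I(F)=\Lambda_I(F)$ for all free modules~$F$.
 The functor $\zeta$ is an equivalence if and only if the sequential
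completions of free modules have no homology in positive
degrees~\cite[Lemma~1.7, Theorem~4.3, and Section~8]{Pos}.

\Section{Squarefree Values of Polynomials} \label{squarefree-secn}

 In this section and the next one, $R$ is the normalization of a semilocal
Noetherian domain $R_0\supset\boQ$, and $Q$ is its field of fractions.
 The reader may suppose that $R$ is Noetherian, as the additional
generality is only used in Section~\ref{regularity-secn}.
 By the Mori--Nagata theorem~\cite[Theorem~4.10.5]{HS}, $R$ is a Krull
domain.
 The normalization of $R$ in a finite extension of $Q$ is again a ring of
the same kind.

 We write $v_\p$ for the valuation at a height one prime~$\p$.
 For a polynomial $f$ in the variables $t=(t_1,\dotsc,t_n)$, we let
$v_\p(f)$ be the least valuation of a coefficient.

 Let us say that a property holds for \emph{general} $a\in\boQ^n$ if it
holds whenever $a_n$ avoids a finite set, $a_{n-1}$ avoids a finite set
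depending on $a_n$, and so on.
 Finitely many such properties can be imposed at once.
 A nonzero polynomial over a field containing $\boQ$ does not vanish at
a general point.

\begin{lem} \label{complete-bertini}
 Let $T\supset\boQ$ be a complete Noetherian normal local domain with
the field of fractions $L$, and let $f\in L[t]$ be a nonzero squarefree
polynomial.
 Then there is a finite set\/ $\Sigma$ of height one primes of $T$ such
that, for general $a\in\boQ^n$, one has $f(a)\ne0$ and $v_\fP(f(a))\le1$
for all height one primes\/ $\fP\notin\Sigma$.
\end{lem}

\begin{proof}
 The ring $T$ is a finite extension of a power series ring
$k[[x_1,\dotsc,x_d]]$.
 The derivations $\partial_i=\partial/\partial x_i$ extend to $L$, and we
let them act on $L[t]$ coefficientwise.
 Let $L_0\subset L$ be the subfield annihilated by all of them.
 If a quotient $g/h$ of coprime nonzero power series lies in $L_0$, then
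each of $g$ and $h$ divides all its own partial derivatives.
 So both are units, and $g/h\in k$.
 Differentiating minimal polynomials, we see that $L_0$ is algebraic
over~$k$.
 Thus the nonzero elements of $L_0$ are units of~$T$.

 Write $f=f_0f_1$, where $f_0\in L_0[t]$ and no irreducible factor of $f_1$
is proportional to a polynomial over~$L_0$.
 Then $f_1$, $\partial_1f_1$,~\dots, $\partial_df_1$ have no common factor
in~$L[t]$.
 Indeed, let $g$ be an irreducible common factor, scaled so that one of its
coefficients is~$1$.
 Since $f_1$ is squarefree, $g$ divides every $\partial_ig$.
 Comparing degrees and the chosen coefficient, we get $\partial_ig=0$ for
all~$i$, which was excluded.

 Choose $0\ne c\in T$ so that the ring $T_c=T[c^{-1}]$ is preserved by all
the $\partial_i$, contains the coefficients of $f_1$, and has one of them
as a unit.
 Let $\Sigma$ consist of the height one primes containing~$c$.
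 The ideal $J=(f_1,\partial_1f_1,\dotsc,\partial_df_1)$ of the normal domain
$T_c[t]$ is not contained in any prime of height at most one.
 Hence its grade is at least~$2$ (the unit ideal has infinite grade).

 This inequality is preserved by a general specialization.
 For if $J$ is proper, choose a regular sequence $g_1$, $g_2\in J$.
 For all but finitely many $a_n\in\boQ$, the element $t_n-a_n$ avoids
the associated primes of $(g_1,g_2)$.
 Then $J+(t_n-a_n)$ has grade at least~$3$, so its image in
$T_c[t_1,\dotsc,t_{n-1}]$ has grade at least~$2$.
 Continuing in this way, we find that the ideal $J(a)\subset T_c$ lies in no
height one prime for general~$a$.

 Now suppose that $v_\fP(f_1(a))\ge2$ with $\fP\notin\Sigma$.
 Then all the elements $(\partial_if_1)(a)=\partial_i(f_1(a))$ belong to
$\fP T_c$, so $J(a)\subset\fP T_c$, a contradiction.
 It remains to note that $f_0(a)$ is a unit of $T$ for general~$a$.
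\end{proof}

\begin{prop} \label{bertini}
 Let $f\in Q[t]$ be a nonzero squarefree polynomial, and let\/ $\Sigma$ be
a finite set of height one primes of~$R$.
 Then, for general $a\in\boQ^n$, one has $f(a)\ne0$ and
$$
 v_\p(f)\,\le\,v_\p(f(a))\,\le\,v_\p(f)+1
$$
for all height one primes\/ $\p\subset R$, with equality on the left for\/
$\p\in\Sigma$.
\end{prop}

\begin{proof}
 The left inequality is obvious.
 For any fixed $\p$, it is an equality for general $a$, since the residue
field at $\p$ contains~$\boQ$.
 So we are free to enlarge the finite set~$\Sigma$, and we include in it
the primes with $v_\p(f)\ne0$.

 Let $T_1$,~\dots, $T_r$ be the normalizations of the quotients of
the completion of $R_0$ by its minimal primes.
 These are complete normal local domains containing~$R$.
 An element of $Q$ lying in all of them lies in $R$, because integral
dependence on an ideal can be tested modulo the minimal primes and after
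a faithfully flat extension~\cite[Propositions~1.1.5 and~1.6.2]{HS}.
 Hence the Krull domain $R$ is defined by the restrictions to $Q$ of
the valuations $v_\fP$ at the height one primes of the rings~$T_l$.
 By~\cite[Theorem~12.3]{Mat}, for every $\p$ there is such a prime $\fP$
with $v_\fP|_Q=e\,v_\p$ for an integer $e\ge1$.

 As the characteristic is zero, $f$ stays squarefree over the field of
fractions of each~$T_l$.
 Apply Lemma~\ref{complete-bertini} to these rings, and add to $\Sigma$
the height one primes of $R$ lying under the exceptional primes.
 For general $a$ and all $\p\notin\Sigma$ we obtain $v_\p(f(a))\le1$.
\end{proof}

\Section{The Absolute Integral Closure as a Module}

 By a \emph{lattice} we mean a submodule $E$ of a finitely generated free
$R$-module such that $E=\bigcap_\p E_\p$ in $Q\ot_RE$, where $\p$ ranges over
the height one primes.
 These are the reflexive lattices of~\cite[Chapter~VII, \S4]{Bour}.
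 When $R$ is Noetherian, they are simply the finitely generated reflexive
modules.

 Direct summands of lattices are lattices.
 So are the kernels of maps between finitely generated free modules, and
the normalizations of $R$ in finite extensions of~$Q$.
 Two lattices spanning the same vector space agree at almost all~$\p$.
 Hence any lattice $E$ has a finite subset generating all the modules~$E_\p$.
 The module $\End_R(E)$ is a lattice whose localization at $\p$ is
$\End_{R_\p}(E_\p)$.
 Finally, by induction on the rank, any lattice is a finite direct sum of
indecomposable ones.

\begin{prop} \label{spectral}
 Let $E$ be an indecomposable lattice.
 Then there is a finite extension $L$ of $Q$ such that $E$ is isomorphic,
as an $R$-module, to a divisorial fractional ideal of the normalization $S$
of $R$ in~$L$.
\end{prop}

\begin{proof}
 Let $r$ be the rank of~$E$.
 The discriminant of the characteristic polynomial of a generic $r\times r$
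matrix is squarefree in characteristic zero.
 Indeed, suppose that $r\ge2$.
 Its zero set is irreducible, being swept out by the conjugates of
the triangular matrices with equal first two diagonal entries.
 Moreover, it has a simple zero at $u=0$ on the line of block diagonal
matrices with the blocks
$\left(\begin{smallmatrix}0&1\\u&0\end{smallmatrix}\right)$,
$1$,~\dots,~$r-2$.

 Choose $\theta_1$,~\dots, $\theta_n\in\End_R(E)$ generating the endomorphism
module at all primes of height at most one.
 Let $f\in R[t]$ be the discriminant of the characteristic polynomial of
$\sum_it_i\theta_i$.
 Over $Q$, as well as over the residue field at any height one prime $\p$,
the polynomial $f$ is the pull-back of the generic discriminant under
a surjective linear map.
 So $f$ is squarefree, and $v_\p(f)=0$ for all~$\p$.
 By Proposition~\ref{bertini}, there is an endomorphism $\theta$ of $E$ whose
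characteristic polynomial $\chi\in R[z]$ has a nonzero discriminant of
valuation at most~$1$ at every~$\p$.

 Put $S=R[z]/(\chi)$ and $L=Q\ot_RS$. Over a discrete valuation ring, the discriminant of an order differs from
that of the maximal order by the square of the index.
 Therefore $S_\p$ is the integral closure of $R_\p$ in $L$ for every~$\p$.
 Since $S$ is a free $R$-module, we have $S=\bigcap_\p S_\p$, so $S$ is
the integral closure of $R$ in~$L$.

 By the Cayley--Hamilton theorem, $S$ acts on~$E$.
 The eigenvalues of $\theta$ being distinct, $Q\ot_RE$ is a free $L$-module
of rank one.
 The idempotents of $L$ belong to $S$ and $E$ is indecomposable, so $L$ is
a field.
 Thus $E$ is a fractional ideal of~$S$.
 The height one primes $\fP\subset S$ are the primes lying over those of~$R$,
and $E=\bigcap_\p E_\p=\bigcap_\fP E_\fP$.
 So $E$ is divisorial.
\end{proof}

\begin{thm} \label{structure-thm}
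\textup{(a)} The $R$-module $R^+$ is a direct sum of lattices. \par
\textup{(b)} Every indecomposable lattice $E$ is a direct summand of~$R^+$.
\par
\textup{(c)} Suppose that the set of height one primes of $R$ has an infinite
cardinality~$\kappa$.
 Then, for any $E$ as in\/~\textup{(b)}, the decomposition
in\/~\textup{(a)} can be chosen so that at least $\kappa$ of the summands are
isomorphic to~$E$.
\end{thm}

\begin{proof}
 Part~(a): the absolute Galois group of $Q$ acts on $R^+$ by $R$-linear maps
with open stabilizers.
 By Maschke's theorem, $R^+$ is the direct sum of its isotypic components,
indexed by the irreducible representations $\rho$ over $\boQ$ with open
kernel.
 The component of $\rho$ is a direct summand of the normalization of $R$ in
the fixed field of $\ker\rho$.
 Hence it is a lattice.

 Part~(b): we may assume that $R$ is not a field.
 Let $S$ and $L$ be as in Proposition~\ref{spectral}.
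 Then $S^+\simeq R^+$ as $R$-algebras, and
$$
 E\,\simeq\,\{\,y\in L\mid v_\fP(y)\ge n_\fP\text{ for all }\fP\,\}
$$
for some integers $n_\fP$, almost all of them zero.
 Fix any height one prime $\mathfrak Q\subset S$.
 Choose finitely many elements $b_i\in L$ such that $\min_iv_\fP(b_i)$ equals
$-2n_\fP$ for $\fP\ne\mathfrak Q$ and $1-2n_\fP$ for $\fP=\mathfrak Q$.
 Applying Proposition~\ref{bertini} to the ring $S$, the linear polynomial
$\sum_it_ib_i$, and the set $\{\mathfrak Q\}$, we get $b\in L$ with
$$
 v_\fP(b)+2n_\fP\in\{0,1\}\ \text{ for all }\fP,
 \qquad v_{\mathfrak Q}(b)+2n_{\mathfrak Q}=1.
$$
 In particular, $b$ is not a square in~$L$.

 Decompose $S^+$ as in part~(a), using the Galois group of~$L$.
 All the components are lattices over $S$, hence also over~$R$.
 The component of the quadratic character attached to $b$ is
$S^+\cap L\sqrt b$.
 An element $y\sqrt b$ is integral over $S$ if and only if
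$2v_\fP(y)+v_\fP(b)\ge0$ for all~$\fP$.
 By the choice of $b$, this means that $v_\fP(y)\ge n_\fP$ for all~$\fP$.
 So this component is isomorphic to~$E$.

 Part~(c): the element $b$ has an odd valuation at $\mathfrak Q$, and at only
finitely many other primes.
 As $\mathfrak Q$ varies, we therefore obtain at least $\kappa$ classes
modulo squares.
 They correspond to distinct components of the same decomposition.
\end{proof}

\begin{cor} \label{complete-case}
 Let $R\supset\boQ$ be a complete Noetherian normal local domain of
dimension at least~$2$.
 Then the $R$-module $R^+$ is given by the formula~\eqref{main-formula}.
\end{cor}

\begin{proof}
 The ring $R$ is finite over some $k[[x_1,\dotsc,x_d]]$ with $d\ge2$.
 The series $x_1-g(x_2)$ with $g(0)=0$ generate $|k|^{\aleph_0}=|R|$ distinct
primes, so $R$ has at least $|R|$ primes of height one.
 Indecomposable finitely generated $R$-modules have local endomorphism rings.
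 By Theorem~\ref{structure-thm}(a) and Azumaya's theorem, $R^+$ is a direct
sum of indecomposable lattices with uniquely determined multiplicities.
 Every multiplicity is at least $|R|$ by Theorem~\ref{structure-thm}(c), and
at most $|R^+|=|R|$.
\end{proof}

 Over a Noetherian normal domain, the lattices are exactly the modules $E$
occurring in exact sequences
\begin{equation} \label{second-syzygy}
 0\rarrow E\rarrow F_1\rarrow F_0\rarrow N\rarrow0
\end{equation}
with finitely generated free modules $F_0$ and~$F_1$.
 (To produce such a sequence, dualize a presentation of $\Hom_R(E,R)$.)
 So $R^+$ behaves as a second syzygy of all the finitely generated modules
at once.

\begin{cor} \label{test-module}
 Assume that $R$ is Noetherian.
 Let $M$ be any $R$-module and $i\ge1$.
 Then\/ $\Tor^R_i(R^+,M)=0$ if and only if the flat dimension of $M$ is at
most $i+1$.
 Similarly, $\Ext_R^i(R^+,M)=0$ if and only if the injective dimension of $M$
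is at most $i+1$.
\end{cor}

\begin{proof}
 By Theorem~\ref{structure-thm}(a--b), the first condition means that
$\Tor_i^R(E,M)=0$ for all lattices~$E$.
 By~\eqref{second-syzygy}, this is the vanishing of $\Tor_{i+2}^R(N,M)$ for
all finitely generated modules~$N$.
 The argument for $\Ext$ is the same.
\end{proof}

\Section{Weak Proregularity in Absolute Integral Closures}

\begin{lem} \label{uniform-lemma}
 Let $R$ be a Noetherian ring, $I=(\s)\subset R$ an ideal, and $c$
the supremum of the integers $i$ with $H^i_I(R)\ne0$.
 Fix $i\ge1$.
 Then the towers $H_i(\s^n;M)$ are pro-zero for all $R$-modules $M$ if and
only if $i>c$.
\end{lem}

\begin{proof}
 Let $i>c$.
 Then the functor $H^i_I$ vanishes on all modules, by descending induction
on~$i$.
 So for any injective module $J$ we have
$$
 \varinjlim\nolimits_n\Hom_R(H_i(\s^n;M),J)=H^i_I(\Hom_R(M,J))=0.
$$
 Choosing $J$ to contain a given term of the tower, we see that some
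transition map into this term is zero.

 Now let $1\le i\le c$, and let $J$ be an injective cogenerator.
 The tower $H_c(\s^n;J)$ is not pro-zero, as its limit is
$\Hom_R(H^c_I(R),J)\ne0$.
 The towers of free modules are pro-zero in positive degrees.
 By the long exact sequences, the tower $H_i(\s^n;M)$ is not pro-zero for
a $(c-i)$-th syzygy $M$ of~$J$.
\end{proof}

\begin{thm} \label{wpr-thm}
 Let $R\supset\boQ$ be a semilocal Noetherian domain with finite
normalization.
 Let $I=(\s)$ be a finitely generated ideal of $R^+$, and let $c$ be
the supremum of the integers $i$ with $H^i_I(R^+)\ne0$.
 Fix $j\ge1$. \par
\textup{(a)} The tower $H_j(\s^n;R^+)$ is pro-zero if and only if
$j\ge c-1$.
 In particular, $I$ is weakly proregular if and only if $c\le2$. \par
\textup{(b)} Let $F$ be a nonzero free $R^+$-module.
 Then\/ $\varprojlim_nH_j(\s^n;F)=0$, while\/
$\varprojlim^1_nH_j(\s^n;F)\ne0$ if and only if $j\le c-2$.
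\end{thm}

\begin{proof}
 Passing to a finite extension, we may assume that $R$ is normal and
contains~$\s$.
 Since $R$ is a direct summand of $R^+$, the number $c$ is the one of
Lemma~\ref{uniform-lemma} for the ideal $(\s)\subset R$.

 Part~(a): take the direct sum of a family of
sequences~\eqref{second-syzygy} in which every lattice occurs as $E$ and
every finitely generated module occurs as~$N$.
 Denote its extreme terms by $\mathbb E$ and~$\mathbb N$.
 Pro-vanishing for a direct sum means that the same transition maps vanish
for all the summands.
 Hence, by Theorem~\ref{structure-thm}(a--b), the tower $H_j(\s^n;R^+)$ is
pro-zero if and only if $H_j(\s^n;\mathbb E)$ is.
 By the long exact sequences, this is equivalent to the pro-vanishing of
$H_{j+2}(\s^n;\mathbb N)$.
 Every module is a direct limit of finitely generated ones, so the latter
condition holds if and only if the towers $H_{j+2}(\s^n;M)$ are pro-zero for
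all~$M$.
 It remains to apply Lemma~\ref{uniform-lemma}.

 Part~(b): by Theorem~\ref{structure-thm}(a), the tower $Y_n=H_j(\s^n;F)$ is
a direct sum of pro-zero towers~$Y^\alpha$.
 Their product $Y'$ has zero limit.
 So $\varprojlim Y=0$, and $\varprojlim(Y'/Y)$ embeds into
$\varprojlim^1Y$.
 If $j\ge c-1$, then $Y$ is pro-zero and $\varprojlim^1Y=0$.

 Otherwise, there is a term $Y_{n_0}$ receiving no zero transition map.
 Since each $Y^\alpha$ is pro-zero, we can choose distinct indices $\alpha_n$
and elements $y_n\in Y_n^{\alpha_n}$, $\,n\ge n_0$, with nonzero images
in~$Y_{n_0}$.
 For $l\ge n_0$, the images of the $y_n$ with $n\ge l$ are the components of
an element of~$Y'_l$.
 These elements form a nonzero element of $\varprojlim(Y'/Y)$.
\end{proof}

\begin{cor} \label{three-categories}
 In the setting of Theorem~\ref{wpr-thm}, the following holds for the ring
$R^+$ and the ideal~$I$. \par
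\textup{(a)} The functor $\beta$ is an equivalence if and only if $c\le2$.
 For $c\ge3$, the contramodule $\Delta_I(R^+)$ is not quotseparated. \par
\textup{(b)} The functor $\zeta$ is an equivalence if and only if $c\le3$.
 The sequential completion of $R^+$ has nonzero homology in a degree $j\ge1$
if and only if $j\le c-3$.
\end{cor}

\begin{proof}
 Combine Theorem~\ref{wpr-thm}(b) with the sequences~\eqref{milnor} and
the criteria recalled in Section~\ref{notation}.
 The second assertion of~(a) also uses~\cite[Lemma~1.4]{Pos}.
\end{proof}

 If $(R,\m)$ is local and $I=\m R^+$, then $c=\dim R$ by Grothendieck's
nonvanishing theorem.
 This gives the count stated at the beginning of the Introduction.

\Section{Vanishing of Tor and Regularity} \label{regularity-secn}

\begin{thm} \label{regularity-thm}
 Let $(R,\m,k)$ be a Noetherian local domain containing\/~$\boQ$, and let
$i\ge1$.
 Then\/ $\Tor_i^R(R^+,k)=0$ if and only if $R$ is regular and\/
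$\dim R\le i+1$.
\end{thm}

\begin{proof}
 For a regular ring, this is Corollary~\ref{test-module}.
 So we assume that $\Tor_i^R(R^+,k)=0$ and show that $R$ is regular.
 Let $R'$ be the normalization of~$R$.
 By Theorem~\ref{structure-thm}(b),
\begin{equation} \label{lattice-vanishing}
 \Tor_i^R(k,E)=0\quad\text{for all lattices $E$ over $R'$}.
\end{equation}
 If $R'$ is finite over $R$, we are done at once.
 Indeed, in this case all the lattices, including $R'$ and a second syzygy of
$R'/\m R'$ over $R'$, have finite projective dimension over~$R$.
 Hence so does the nonzero $k$-vector space $R'/\m R'$.

 In general, suppose that $R$ is not regular.
 Let $X$ be the acyclic closure of $k$ over~$R$.
 This is a commutative DG-algebra and a minimal free resolution
of~$k$ \cite[Theorem~6.3.5]{Av}.
 As $R$ is not regular, $X$ has a variable $\tau$ of degree~$2$.
 There is an $R$-linear derivation $\xi$ of $X$ of degree~$-2$ which commutes
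with the differential and satisfies $\xi(\tau)=1$ \cite[Lemma~6.3.3]{Av}.
 It acts on the algebra $C=\Tor^R(k,R')=H(X\ot_RR')$, and $C_i=0$
by~\eqref{lattice-vanishing}.
 Fix a maximal ideal $\m'\subset R'$ with the residue field~$k'$.
 We denote images in $\Tor^R(k,k')=X\ot_Rk'$ by a bar.

 We claim that $\xi\bar x=0$ for all $x\in C_2$.
 Otherwise, $u=\xi x$ is a unit in $(C_0)_{\m'}$.
 Write $i=2n+\epsilon$ with $\epsilon\in\{0,1\}$.
 For $y\in C_\epsilon$ we have $0=\xi^n(x^ny)=n!\,u^ny$, so
$(C_\epsilon)_{\m'}=0$.
 Hence $\epsilon=1$, and the module $M=R'_{\m'}$ satisfies $\Tor_1^R(k,M)=0$.
 Then $M/\m^lM$ is flat over $R/\m^l$ for every $l$, so the $\m$-adic
completion of $M$ is flat over~$R$ \cite[Tag~0912]{SP}.
 The map $R'\rarrow k'$ factorizes through this completion.
 So $\bar x=0$, contrary to our assumption.
 Applying the claim to $\xi^{b-1}x$, we get
\begin{equation} \label{xi-vanishing}
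 \xi^b\bar x=0\quad\text{for all $x\in C_{2b}$ and $b\ge1$}.
\end{equation}

 Now choose $j\ge2$ such that $i+j=2n$ is even.
 Let $X_{<j}\subset X$ be the subcomplex of terms of degree less than~$j$.
 Put $G=X_{<j}\ot_RR'$, and let $E$ be the kernel of
$G_{j-1}\rarrow G_{j-2}$.
 Let $G'$ be the complex obtained from $G$ by adding the lattice $E$ in
degree~$j$.
 The augmentation $X\rarrow k'$ factorizes through a chain map
$X\rarrow G'$.
 So the class $\bar\tau^n\in\Tor^R_{2n}(k,k')$, which comes from
$H_{2n}(X\ot_RX)$, also comes from $H_{2n}(X\ot_RG')$.
 Since $H_{2n}(X\ot_RG'/G)=\Tor^R_i(k,E)=0$, it comes from
$H_{2n}(X\ot_RG)$.

 The homology of $X\ot_RX_{<j}$ is a graded $k$-vector space concentrated in
degrees less than~$j$.
 Choose cycles $h_\alpha$ representing a homogeneous basis.
 They define a quasi-isomorphism from a direct sum of shifts of $X$ to
$X\ot_RX_{<j}$.
 It remains a quasi-isomorphism after tensoring with $R'$, so the $h_\alpha$
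generate $H(X\ot_RG)$ over~$C$.
 Thus
$$
 \bar\tau^n=\sum\nolimits_\alpha\bar x_\alpha\bar h_\alpha
$$
with homogeneous elements $x_\alpha\in C$ of positive degrees.
 Apply $\xi^n$ to this equation.
 The left-hand side becomes $n!$.
 The right-hand side becomes zero, by the Leibniz rule
and~\eqref{xi-vanishing}.
 This contradiction proves the theorem.
\end{proof}

\Section{Idealistically Complete and Torsion Complexes}

 In this section, $R$ is an arbitrary ring and $I=(\s)$ is a finitely
generated ideal such that $R/I$ is Noetherian.
 Then the completion $B=\Lambda_I(R)$ is a Noetherian ring with
$B/I^nB=R/I^n$ \cite[Tags~05GG and~05GH]{SP}.
 Put $K=K(R;\s)$.

 Given a complex $Y$, we denote by $\Loc(Y)$ the localizing subcategory of
$\sD(R\modl)$ generated by~$Y$.
 One has $\Kinf\in\Loc(K)$, and $K$ is self-dual up to a shift.
 Hence the functor $K\ot_R{-}$ detects isomorphisms between sequentially
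complete complexes, as well as between sequentially torsion ones.

\begin{lem} \label{completion-lemma}
\textup{(a)} The tower $K\ot_RI^nB$ is pro-zero in\/ $\sD(R\modl)$. \par
\textup{(b)} For any complex $M$, the natural morphisms
$$
 B\lot_RM\rarrow\boL\Lambda_I(M)
 \quad\text{and}\quad
 \boR\Gamma_I(M)\rarrow\boR\Hom_R(B,M)
$$
become isomorphisms after tensoring with~$K$.
\end{lem}

\begin{proof}
 Part~(a): let $Z'\subset Z$ be the boundaries and the cycles of
the complex $K\ot_RB$.
 We have $IZ\subset Z'$.
 By the Artin--Rees lemma, there is an integer $e$ such that
$Z\cap I^n(K\ot_RB)\subset I^{n-e}Z'$ for all $n\ge e$.
 So the homology towers are pro-zero.
 The complexes are uniformly bounded, and a sufficiently long composition of
morphisms between them vanishing on homology is zero in the derived category.

 Part~(b): use the exact sequences
$0\rarrow I^nB\rarrow B\rarrow R/I^n\rarrow0$.
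 Up to a shift, the cones of the two morphisms are the homotopy limit of
$I^nB\lot_RM$ and the homotopy colimit of $\boR\Hom_R(I^nB,M)$.
 By part~(a), they are annihilated by $K\ot_R{-}$.
\end{proof}

 Write $V(I)$ for the set of primes $\p\supset I$, and $k(\p)$ for
the residue fields.

\begin{lem} \label{support-lemma}
 If $Y$ is sequentially torsion, then\/ $\Loc(Y)$ is generated by
the fields $k(\p)$ with\/ $\p\in V(I)$ and $k(\p)\lot_RY\ne0$.
\end{lem}

\begin{proof}
 The complex $k(\p)\lot_RY$ belongs to $\Loc(Y)$ and is a direct sum of
shifts of~$k(\p)$.
 So the fields in question belong to $\Loc(Y)$.
 Conversely, $\Kinf\in\Loc(R/I)$, since it is a bounded complex with
$I$-torsion cohomology.
 Hence $Y\simeq\Kinf\ot_RY$ belongs to $\Loc(R/I\lot_RY)$.
 Now apply Neeman's classification of localizing
subcategories~\cite[Theorem~2.8]{Nee} to the Noetherian ring~$R/I$.
\end{proof}

 We define the subset $W\subset V(I)$ by
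$$
 W=\{\,\p\in V(I)\mid\Tor_i^R(B,k(\p))=0\text{ for all }i>0\,\}.
$$

\begin{thm} \label{classification-thm}
\textup{(a)} A complex $M$ is idealistically complete if and only if it is
sequentially complete and $k(\p)\lot_RM=0$ for all\/
$\p\in V(I)\setminus W$. \par
\textup{(b)} A complex $M$ is idealistically torsion if and only if it is
sequentially torsion and\/ $\boR\Hom_R(k(\p),M)=0$ for all\/
$\p\in V(I)\setminus W$. \par
\textup{(c)} Nonzero complexes of either kind exist if and only if $W$ is
nonempty. \par
\textup{(d)} The ideal $I$ is weakly proregular if and only if $W=V(I)$.
\end{thm}

\begin{proof}
 Let $Y$ be the cone of the morphism $K\rarrow K\ot_RB$.
 For $\p\in V(I)$, one has $k(\p)\lot_RY=0$ exactly when $\p\in W$.
 The complex $\boL\Lambda_I(M)$ is always sequentially complete, and
$\boR\Gamma_I(M)$ is always sequentially torsion.
 By Lemma~\ref{completion-lemma}(b), a sequentially complete complex $M$ is
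idealistically complete if and only if $Y\lot_RM=0$.
 Likewise, a sequentially torsion complex $M$ is idealistically torsion if
and only if $\boR\Hom_R(Y,M)=0$.
 Lemma~\ref{support-lemma} now yields (a) and~(b).

 For distinct primes $\p$ and $\q$, some element of $R$ acts by zero on one
of the two residue fields and invertibly on the other.
 So $k(\p)\lot_Rk(\q)=0=\boR\Hom_R(k(\p),k(\q))$.
 Thus, for $\q\in V(I)$, the module $k(\q)$ is a complex of either kind if and
only if $\q\in W$.
 If $W$ is empty and $M$ is a complex of either kind, then
Lemma~\ref{support-lemma} applied to $K$ shows that $K\ot_RM$ is acyclic.
 Hence $M=0$, which proves~(c).

 Finally, $I$ is weakly proregular if and only if all the sequentially
complete complexes are idealistically
complete~\cite[Proposition~5.2 and its proof]{Pos}.
 By the above, this is equivalent to $W=V(I)$.
\end{proof}

\begin{ex} \label{any-subset-ex}
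 Given a ring $R_0$ and an $R_0$-module $F$, put
\begin{equation} \label{trivial-extension}
 P=R_0[s],\qquad D=F[s,s^{-1}]/F[s],\qquad R=P\oplus D,
\end{equation}
with $D^2=0$, and let $I=(s)$.
 Then $R/I^n=P/s^nP$.
 The complex $Y$ of the previous proof has a single homology module $F$,
in degree~$2$.

 Let $R_0$ be Noetherian, and let $F=\bigoplus_{\p\in Z}k(\p)$ for a subset
$Z\subset\Spec R_0$.
 Then $W$ is the complement of~$Z$.
 So every subset occurs as~$W$.
 In particular, if $R_0=F$ is a field, then the only idealistically complete
complex and the only idealistically torsion complex are zero.
\end{ex}

\Section{Homological Dimension of the Idealistic Functors}

 The main point of this section is that the homology modules
$\Tor^R_i(B,k(\p))$ either vanish for all $i>0$ or are nonzero for
infinitely many~$i$.
 We start with the local case.

\begin{lem} \label{hopf-lemma}
 Let $(R,\m,k)$ be a local ring with a finitely generated maximal ideal, and
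let $B$ be its\/ $\m$-adic completion.
 If $C=\Tor^R(B,k)$ is concentrated in finitely many degrees, then it is
finite-dimensional over~$k$.
\end{lem}

\begin{proof}
 The graded-commutative $k$-algebra $H=\Tor^R(k,k)$ has a counital
comultiplication which is an algebra homomorphism.
 It is induced by the map $a\ot b\longmapsto a\ot1\ot b$ from $k\lot_Rk$ to
$$
 k\lot_Rk\lot_Rk\,\simeq\,(k\lot_Rk)\ot_k(k\lot_Rk).
$$
 The algebra homomorphism $C\rarrow H$ is an edge map of the spectral
sequence
$$
 \Tor_p^B(k,k)\ot_kC_q\,\Longrightarrow\,H_{p+q}.
$$
 The spaces $\Tor_p^B(k,k)$ are finite-dimensional, as $B$ is Noetherian.

 Suppose that some $C_j$ is infinite-dimensional, and choose the least
such~$j$.
 By the spectral sequence, the spaces $H_i$ with $i<j$ and the kernel of
$C_j\rarrow H_j$ are finite-dimensional.
 So the primitive elements have finite codimension in $H_j$, and the image of
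$C_j$ contains infinitely many linearly independent primitive elements
$v_1$, $v_2$,~\dots{}
 The component in $H_j^{\ot n}$ of the iterated comultiplication of
$v_1\dotsm v_n$ is
$$
 \sum\nolimits_\sigma\pm\,v_{\sigma(1)}\ot\dotsb\ot v_{\sigma(n)}\,\ne\,0,
$$
where $\sigma$ ranges over all permutations.
 Hence $C_{nj}\ne0$ for all $n$, a contradiction.
\end{proof}

\begin{prop} \label{rigidity}
 Under the assumptions of Lemma~\ref{hopf-lemma}, one has $C_i=0$ for all
$i>0$.
\end{prop}

\begin{proof}
 First we observe that $C_1=0$.
 Indeed, by Lemma~\ref{completion-lemma}(a), the tower $\Tor^R_1(\m^nB,k)$ is
pro-zero.
 So $C_1$ embeds into $\Tor_1^R(R/\m^n,k)=\m^n/\m^{n+1}$ for large~$n$.
 These embeddings are compatible with the transition maps, which are zero.

 Next we represent the sequential completion of $R$ by a DG-ring,
as in~\cite{Sh}.
 Let $P=\boZ[x_1,\dotsc,x_e]\rarrow R$ send the variables to generators
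of~$\m$.
 Choose a commutative DG-algebra resolution $\widetilde R\rarrow R$ over $P$
whose terms are free $P$-modules.
 Let $A$ be its termwise $(x)$-adic completion.
 Since $P$ is Noetherian, $A$ computes the sequential completion
of~$R$ \cite[Corollary~5.25]{PSY}.
 So its homology modules are $(x)$-contramodules, vanishing in degrees
above~$e$.
 The map $\widetilde R\rarrow B$ extends to a morphism of DG-rings
$A\rarrow B$.
 The cone of $\widetilde R\rarrow A$ becomes acyclic after tensoring with
the Koszul complex.
 Therefore $A\lot_{\widetilde R}k\simeq k$, and $B\lot_Ak\simeq B\lot_Rk$.
 It suffices to show that $A\rarrow B$ is a quasi-isomorphism.

 Let $M$ be a DG-module over $A$ whose homology consists of contramodules and
vanishes in low degrees.
 If $H_i(M)$ is its lowest nonzero homology module, then the lowest homology
module of $M\lot_Ak$ is $H_i(M)/(x)H_i(M)$.
 This is nonzero by the Nakayama lemma for
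contramodules~\cite[Tag~09B9]{SP}.
 We draw two conclusions.

 Firstly, take for $M$ the cone of $A\rarrow B$.
 Then $M\lot_Ak$ has no homology in degrees $\le1$, hence neither does~$M$.
 So $H_0(A)=B$.

 Secondly, if $M\lot_Ak$ has finite-dimensional homology, then $M$ is
a perfect DG-module.
 For an element of $H_i(M)$ that is nonzero modulo $(x)$ defines a morphism
$A[i]\rarrow M$, and passing to its cone lowers the dimension by one.
 By Lemma~\ref{hopf-lemma}, the DG-module $B$ is perfect over~$A$.

 Let $t$ be the top degree of the homology of~$A$.
 Choose an associated prime $\q$ of the $B$-module $H_t(A)$, and let $A_\q$ be
the corresponding localization of~$A$.
 The complex $B\lot_AB_\q$ is perfect over the local ring $B_\q$, and its
homology in degree~$0$ is nonzero.
 Let $l\ge0$ be the top degree of its minimal free model.
 Then $H_i(B\lot_AN)=0$ for all $B_\q$-modules $N$ and all $i>l$, while
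$H_l(B\lot_Ak(\q))\ne0$.

 An embedding of $k(\q)$ into $H_t(A_\q)$ gives a distinguished triangle
$$
 k(\q)[t]\rarrow A_\q\rarrow Y\rarrow k(\q)[t+1].
$$
 The homology of $Y$ consists of $B_\q$-modules situated in the degrees from
$0$ to~$t$.
 Hence $H_{t+l+1}(B\lot_AY)=0$.
 It follows that the nonzero module $H_l(B\lot_Ak(\q))$ embeds into
$H_{t+l}(B\lot_AA_\q)=H_{t+l}(B_\q)$.
 Thus $t=0$, and $A\rarrow B$ is a quasi-isomorphism.
\end{proof}

\begin{thm} \label{dimension-thm}
 Let $I$ be a finitely generated ideal in a ring $R$ such that $R/I$ is
Noetherian.
 Then the following conditions are equivalent:
\begin{enumerate}
\item $I$ is weakly proregular;
\item the functor\/ $\boL\Lambda_I$ has finite homological dimension;
\item the functor\/ $\boR\Gamma_I$ has finite homological dimension;
\item the complex\/ $\boL\Lambda_I(k(\p))$ has bounded homology for every\/
$\p\in V(I)$.
\end{enumerate}
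 In particular, if $R$ has finite weak global dimension, then $I$ is weakly
proregular.
\end{thm}

\begin{proof}
 Condition~(1) implies (2) and~(3) by~\cite[Corollaries~4.28 and~5.27]{PSY}.
 For $\p\in V(I)$, the homology modules of $B\lot_Rk(\p)$ and
$\boR\Hom_R(B,k(\p))$ are annihilated by~$I$.
 So Lemma~\ref{completion-lemma}(b) gives
$$
 \boL\Lambda_I(k(\p))\simeq B\lot_Rk(\p),\qquad
 \boR\Gamma_I(k(\p))\simeq\boR\Hom_R(B,k(\p)).
$$
 The second complex is the dual of the first one over~$k(\p)$.
 Hence each of (2) and~(3) implies~(4), and so does finiteness of the weak
global dimension.

 Assume~(4), and let $\p\in V(I)$.
 The maximal ideal of $R_\p$ is finitely generated.
 The completion $B'$ of $R_\p$ is also the completed local ring of $B$ at
$\p B$, so it is flat over~$B$.
 The $B$-modules $\Tor_i^R(B,k(\p))$ are vector spaces over $k(\p)$, and
tensoring with $B'$ does not change them.
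 Thus $\Tor_i^R(B,k(\p))=\Tor_i^{R_\p}(B',k(\p))$.
 Proposition~\ref{rigidity} shows that $\p\in W$.
 Now (1) follows from Theorem~\ref{classification-thm}(d).
\end{proof}

\begin{ex} \label{coherent-ex}
 The Noetherianity assumption in Theorem~\ref{dimension-thm} cannot be
weakened to coherence.
 Let $k$ be a field and $R_0=k[z_1,z_2,\dotsc]/(z_1^2,z_2^2,\dotsc)$.
 Consider the flat module
$$
 F=\varinjlim\,(R_0\overset{z_1}\rarrow R_0\overset{z_2}\rarrow R_0\rarrow
 \dotsb),
$$
which has projective dimension at most~$1$.
 It is nonzero since $z_1\dotsm z_n\ne0$, but $F\ot_{R_0}F=0$ since
$z_n^2=0$.
 Define $P$, $D$, and $R$ by~\eqref{trivial-extension}.
 The ring $R/sR=R_0$ is coherent.
 The ideal $I=(s)$ is not weakly proregular, because the $s$-torsion in $R$
is unbounded.

 However, $D\lot_PD=0$, so $D\simeq R\lot_PD$.
 The projective dimension of $D$ is at most $2$ over $P$, hence also
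over~$R$.
 Consequently, the $R$-modules $P=R/D$ and $R/I^n=P/s^nP$ have projective
dimensions at most $3$ and $4$, respectively.
 So both $\boL\Lambda_I$ and $\boR\Gamma_I$ have homological dimension at
most~$4$.
\end{ex}

\Section{Conclusion}

 The absolute integral closure of a semilocal Noetherian normal domain
containing $\boQ$ is a direct sum of reflexive modules, and all
the indecomposable ones occur.
 Its homological properties as a module are therefore those of a universal
second syzygy.
 This accounts for the number two both in the criterion for weak
proregularity and in the criterion for regularity.
 It also shows that the nonquotseparated contramodules and the three distinct
triangulated categories of~\cite{Pos} are present over a classical ring.

 As to the idealistic functors, when $R/I$ is Noetherian there are just two
possibilities at each point $\p\in V(I)$.
 Either the residue field $k(\p)$ is idealistically complete and torsion, or
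both functors have unbounded homology on it.
 Weak proregularity means that the first possibility holds everywhere.
 If the second one holds everywhere, no nonzero idealistic complexes exist.
 This supports the proposal of~\cite{Pos} to work with the derived categories
of quotseparated contramodules and of torsion modules instead.

 We have no classification of idealistic complexes when $R/I$ is not
Noetherian, and Example~\ref{coherent-ex} shows that the answer has to be
different there.
 In particular, we do not know the homological dimension of the idealistic
functors over $R^+$ when $c\ge3$.

\begin{thebibliography}{99}

\bibitem{As}
 E.~F.~Assmus, Jr.
 On the homology of local rings.
\textit{Illinois J.\ Math.}\ \textbf{3}, 1959.

\bibitem{Av}
 L.~L.~Avramov.
 Infinite free resolutions.
 In: \textit{Six lectures on commutative algebra}, Progress in Math.\ 166,
Birkh\"auser, 1998.

\bibitem{BNR}
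 A.~Beauville, M.~S.~Narasimhan, S.~Ramanan.
 Spectral curves and the generalised theta divisor.
\textit{J.\ Reine Angew.\ Math.}\ \textbf{398}, 1989.

\bibitem{Bh}
 B.~Bhatt.
 Cohen--Macaulayness of absolute integral closures.
 arXiv:2008.08070.

\bibitem{BIM}
 B.~Bhatt, S.~B.~Iyengar, L.~Ma.
 Regular rings and perfect(oid) algebras.
\textit{Comm.\ Algebra} \textbf{47}, 2019.
 arXiv:1803.03229.

\bibitem{Bour}
 N.~Bourbaki.
\textit{Commutative algebra, Chapters 1--7}.
 Springer, 1989.

\bibitem{DP}
 A.~Deopurkar, A.~Patel.
 Vector bundles and finite covers.
\textit{Forum Math.\ Sigma} \textbf{10}, 2022.

\bibitem{EG}
 E.~G.~Evans, P.~Griffith.
 Local cohomology modules for normal domains.
\textit{J.\ London Math.\ Soc.}\ (2) \textbf{19}, 1979.

\bibitem{Fl}
 H.~Flenner.
 Die S\"atze von Bertini f\"ur lokale Ringe.
\textit{Math.\ Ann.}\ \textbf{229}, 1977.

\bibitem{LC}
 A.~Grothendieck.
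\textit{Local cohomology} (notes by R.~Hartshorne).
 Lecture Notes in Math.\ 41, Springer, 1967.

\bibitem{Hay}
 K.~Hayashi.
 Regular rings and perfectoid towers.
 arXiv:2605.27337.

\bibitem{HH}
 M.~Hochster, C.~Huneke.
 Infinite integral extensions and big Cohen--Macaulay algebras.
\textit{Ann.\ of Math.}\ \textbf{135}, 1992.

\bibitem{HS}
 C.~Huneke, I.~Swanson.
\textit{Integral closure of ideals, rings, and modules}.
 Cambridge University Press, 2006.

\bibitem{Iv}
 B.~Iversen.
 Amplitude inequalities for complexes.
\textit{Ann.\ Sci.\ \'Ecole Norm.\ Sup.}\ (4) \textbf{10}, 1977.

\bibitem{Jor}
 P.~J\o rgensen.
 Amplitude inequalities for differential graded modules.
\textit{Forum Math.}\ \textbf{22}, 2010.

\bibitem{Mat}
 H.~Matsumura.
\textit{Commutative ring theory}.
 Cambridge University Press, 1986.

\bibitem{Nee}
 A.~Neeman.
 The chromatic tower for $D(R)$.
\textit{Topology} \textbf{31}, 1992.

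\bibitem{Pat}
 S.~Patankar.
 Vanishing of Tors of absolute integral closures in equicharacteristic zero.
\textit{Trans.\ Amer.\ Math.\ Soc.\ Ser.~B} \textbf{11}, 2024.

\bibitem{PSY}
 M.~Porta, L.~Shaul, A.~Yekutieli.
 On the homology of completion and torsion.
\textit{Algebr.\ Represent.\ Theory} \textbf{17}, 2014.

\bibitem{Pos}
 L.~Positselski.
 Remarks on derived complete modules and complexes.
\textit{Math.\ Nachr.}\ \textbf{296}, 2023.

\bibitem{Schw}
 R.~L.~E.~Schwarzenberger.
 Vector bundles on algebraic surfaces.
\textit{Proc.\ London Math.\ Soc.}\ (3) \textbf{11}, 1961.

\bibitem{Sh}
 L.~Shaul.
 Completion and torsion over commutative DG rings.
\textit{Israel J.\ Math.}\ \textbf{232}, 2019.

\bibitem{SP}
\textit{The Stacks Project}.
 \texttt{https://stacks.math.columbia.edu}

\bibitem{Yek}
 A.~Yekutieli.
 Weak proregularity, derived completion, adic flatness, and prisms.
\textit{J.\ Algebra} \textbf{583}, 2021.
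 arXiv:2002.04901.

\end{thebibliography}

\end{document}
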